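\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\lat}{\mathrm{lat}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[The exponential rate of higher-order packing bounds]{The exponential rate of three-point and higher-order bounds for sphere packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

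\begin{document}

\begin{abstract}
We determine the exponential rates of the three-point bounds of Cohn, de Laat, and Salmon for sphere packings and lattice packings in $\R^n$. Both bounds are $2^{-(0.6044\ldots+o(1))n}$, like the linear programming bound. The same holds for the $k$-point semidefinite programming bound whenever $\log k=o(n)$, and for the lattice bound based on $\ell\le n^{1/5}$ vectors, even if all their integer combinations are constrained.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The linear programming bound $\Delta_2(n)$ of Cohn and Elkies \cite{CE} limits the density of a sphere packing in $\R^n$ by means of its pair correlations. Its strength in high dimensions was recently determined by OpenAI \cite[Chapter~1]{OAI}:
\begin{equation}\label{eq:LP}
\Delta_2(n)=\left(\frac{e}{2\pi}+o(1)\right)^{n/2}=2^{-(0.6044\ldots+o(1))n}.
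\end{equation}
This improves the exponent $0.5990\ldots$ of Kabatiansky and Levenshtein \cite{KL}, and it also shows that pair correlations can do no better. Meanwhile, the densest packings known have density only $2^{-(1+o(1))n}$; see \cite{Klartag,GGS} for the lower-order factors.

The obvious next step is to consider more than two points at a time. Building on work of Schrijver \cite{Schrijver} and Bachoc and Vallentin \cite{BV} for codes, Cohn, de Laat, and Salmon \cite{CdLS} introduced two three-point bounds in Euclidean space. One applies to all packings and gave record bounds in dimensions $4$ through $7$ and $9$ through $16$. The other applies to lattices and appears to be sharp in dimension $4$.

Each of these bounds is the beginning of a hierarchy. For general packings it is the $k$-point hierarchy of \cite{dLMOV,CdLS}. For lattices it is the Euclidean counterpart of the hierarchies for linear codes in \cite{CJJ,LL,CJJLL}, which were proposed as a way to improve the asymptotic linear programming bounds. The exponential rates of the two-point programs are now known, for codes and spheres as well \cite{Salmon}, but to our knowledge those of the Euclidean three-point bounds were not. In this paper we determine them, along with the rates of both hierarchies up to a level that grows with the dimension.

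We first recall the $k$-point bound \cite[Definition~2.2]{CdLS}. Fix $r>0$, and let $I_k$ be the space of sets of at most $k$ points in $\R^n$ at mutual distances at least $r$. For $f\colon\R^n\times\R^n\times I_{k-2}\to\R$ and $S\in I_k$, let
\[
B_kf(S)=\sum_{\substack{J\subseteq S\\|J|\le k-2}}\ \sum_{\substack{x,y\in S\\\{x,y\}\cup J=S}}f(x,y,J).
\]
Then $\Delta_{k,\R^n}$ is the infimum of $\vol(B^n_{r/2})B_kf(\{0\})$ over all continuous, translation-invariant $f$ such that $f(\cdot,\cdot,J)$ is a positive definite kernel for each $J$, $B_kf(S)\le0$ for $|S|\ge2$, and $f(\cdot,0,\emptyset)$ is integrable with integral $1$. Here $B^n_r$ is the ball of radius $r$ about the origin. The bound does not depend on $r$.

\begin{theorem}\label{thm:kpoint}
For each $c\in(0,1/\pi)$ there exists $\eta>0$ such that, for all large $n$ and $2\le k\le e^{\eta n}$,
\[
\tfrac13\vol\big(B^n_{c\sqrt n/2}\big)\le\Delta_{k,\R^n}\le\Delta_2(n).
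\]
\end{theorem}

For lattices, view $X\in(\R^n)^\ell$ as an $n\times\ell$ matrix, and set
\[
S_\ell=\{X:|Xa|\in\{0\}\cup[r,\infty)\text{ for all }a\in\Z^\ell\}.
\]
Call a continuous, integrable function $f\colon(\R^n)^\ell\to\R$ \emph{feasible} if $\widehat f\ge0$, $\widehat f(0)=1$, and $f\le0$ on $S_\ell\setminus\{0\}$. Our Fourier transforms use the kernel $e^{-2\pi i\langle x,\xi\rangle}$. Let $\Delta_{\lat,\ell}(n)$ be the infimum of $\vol(B^n_{r/2})f(0)^{1/\ell}$ over feasible $f$. Poisson summation over $\Lambda^\ell$ shows that it bounds the density of every lattice packing $\Lambda$.

When $\ell=1$, this is $\Delta_2(n)$. When $\ell=2$, it is the strongest form of the lattice three-point bound, proposed in \cite[Remark~4.1]{CdLS}. Our main result is the following.

\begin{theorem}\label{thm:lattice}
For each $c\in(0,1/\pi)$, all large $n$, and $1\le\ell\le n^{1/5}$,
\[
\tfrac12\vol\big(B^n_{c\sqrt n/2}\big)\le\Delta_{\lat,\ell}(n)\le\Delta_2(n).
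\]
\end{theorem}

Since $\vol(B^n_{c\sqrt n/2})^{1/n}\to c\sqrt{\pi e/2}$, we can let $c\to1/\pi$ and apply \eqref{eq:LP}.

\begin{corollary}
If $\log k=o(n)$ and $\ell\le n^{1/5}$, then
\[
\lim_{n\to\infty}\Delta_{k,\R^n}^{1/n}=\lim_{n\to\infty}\Delta_{\lat,\ell}(n)^{1/n}=\sqrt{\frac{e}{2\pi}}.
\]
\end{corollary}

The bound in \cite[Theorem~1.1]{CdLS} lies between $\Delta_{3,\R^n}$ and $\Delta_2(n)$, and the bound in \cite[Theorem~1.4]{CdLS} lies between $\Delta_{\lat,2}(n)$ and $\Delta_2(n)$. Thus each of them improves on linear programming by a factor of only $e^{o(n)}$, however the auxiliary functions and the truncation radius are chosen. Zubrilina \cite{Zubrilina} reached a related conclusion for her modification of the two-point program for lattices.

These results concern the limits of a method. They give no new bound on the packing density itself, and they leave open the conjecture on dimension $4$ in \cite{CdLS}. They also do not cover the full Lasserre hierarchy of \cite{CS}. We have not tried to optimize the exponent $1/5$.

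Both theorems are proved by constructing correlation functions that impersonate a very dense packing. Pair correlations attaining \eqref{eq:LP} were obtained by duality in \cite{VGT}, but we need much finer control over them. For general packings, it then suffices to multiply them together, as in Kirkwood's superposition approximation \cite{Kirkwood}.

For lattices such a product is hard to use, because the linear relations among the vectors $Xa$ lead to large terms in its Fourier transform. We instead impose lower bounds on the determinants of all sublattices at once, by means of an Euler characteristic. This is a form of Arthur's truncation \cite{Arthur} and of the stability condition studied by Grayson \cite{Grayson}. The main new idea is to average the truncation parameters against a signed product measure. The Fourier transform then factors into two-point problems, one for each Gram--Schmidt direction, with no exponential loss.

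In Section~\ref{sec:thresholds}, we construct the signed measure and estimate the resulting Fourier transforms. The use of harmonic measure in a strip there, and the integral that produces the constant $1/\pi$, come from \cite{OAI}.

In Section~\ref{sec:kpoint}, we deduce Theorem~\ref{thm:kpoint}.

Finally, in Section~\ref{sec:lattice}, we prove Theorem~\ref{thm:lattice}.

From now on, we fix $c\in(0,1/\pi)$ and take $r=c\sqrt n$, with $n$ large in terms of $c$. We assume $1\le\ell\le n^{1/5}$ and set
\[
A=\ell+1\qquad\text{and}\qquad B=A\ell^2.
\]
Constants depend only on $c$, except when we are merely checking convergence.

\section{Signed averages of thresholds}\label{sec:thresholds}

\subsection{A signed distribution of radii}

Let
\[
\beta(y)=\log\big(c\sqrt{2\pi}\big)-\frac12\int_0^1\log|x+iy|\,dx.
\]
This function is even, Lipschitz, and decreasing in $|y|$. It satisfies $|y\beta'(y)|\le1/2$ and $\beta(y)=-\frac12\log(2+|y|)+O(1)$.

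\begin{proposition}\label{prop:omega}
There exists $\eta>0$ such that, for all large $n$, there is a real signed measure $\omega$ on $[r,\infty)$ of total mass $1$ with the following properties:
\begin{enumerate}
\item $\int(R/r)^{\eta n}\,d|\omega-\delta_r|(R)\le e^{-\eta n}$;
\item $W(s)=\int R^s\,d\omega(R)$ extends holomorphically to $\Re s<n+2$, with polynomial growth on $0\le\Re s\le n+1$;
\item for $(1-\eta)n\le\Re s\le n+1$ and $t=\Im s$,
\[
|W(s)|\le r^{\Re s}e^{-n\beta(t/n)}(2+|t|/n)^{-\eta n}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
On the strip $0<x<1$, consider the harmonic function
\[
H(x+iy)=\int_\R P_x(y-t)\beta(t)\,dt,\qquad P_x(t)=\frac{\sin\pi x}{2(\cosh\pi t+\cos\pi x)}.
\]
The kernel $P_x$ has integral $x$, and $\beta$ is Lipschitz. Hence $H(x+iy)-x\beta(y)$ is bounded, and it tends to $0$ uniformly in $y$ as $x\to0$ or $x\to1$. Moreover $H(x+iy)\le H(x)$, because $P_x$ and $\beta$ are even and decreasing on $[0,\infty)$.

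As $x\to0$, the kernel $P_x(t)/x$ tends to the probability density $\frac\pi4\sech^2(\pi t/2)$, whose characteristic function is $u/\sinh u$. We have $\log|x+it|=\int_0^\infty(e^{-u}-e^{-xu}\cos tu)\,du/u$. By Gauss's integral for $\psi=\Gamma'/\Gamma$, the mean of $\log|x+it|$ under this density is therefore $\psi((x+1)/2)+\log2$. The integral of this expression over $0\le x\le1$ is $\log(2/\pi)$, so dominated convergence gives
\[
\lim_{x\to0}H(x)/x=\log(\pi c)<0.
\]

Choose $\theta\in(0,1/2)$ with $H(\theta)<0$, and put $L(z)=\log|z+2|$. By the properties above, there exist $\eta_0>0$ and then $\tau\in(0,\theta/4)$ such that
\begin{align*}
H(z)&\le-3\eta_0L(z)&&\text{for }|\Re z-\theta|\le\tau,\\
H(z)&\ge-\eta_0L(z)&&\text{for }0<\Re z\le\tau,\text{ and}\\
H(z)&\ge\beta(\Im z)-\eta_0L(z)&&\text{for }1-\tau\le\Re z<1.
\end{align*}
Let $N=n+2$, and let $Q$ be holomorphic on the strip and real on $(0,1)$, with $\log|Q|=N(H+2\eta_0L)$. In the three regions we have, respectively,
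\begin{equation}\label{eq:Q}
|Q|\le|z+2|^{-\eta_0N},\qquad|Q|\ge|z+2|^{\eta_0N},\qquad|Q|\ge e^{N\beta(\Im z)}|z+2|^{\eta_0N}.
\end{equation}

For a real signed measure $\alpha$ on $\R$, write $\|\alpha\|=\int e^{\tau v/2}\,d|\alpha|(v)$ and $\widetilde\alpha(z)=\int e^{zv}\,d\alpha(v)$. Suppose $\alpha$ is supported in $(-\infty,0]$, so that $|\widetilde\alpha|\le\|\alpha\|$ on $\Re z\ge\tau/2$. Define
\[
I(z)=\frac1{2\pi i}\int_{\Re\zeta=\theta}\frac{Q(\zeta)\widetilde\alpha(\zeta)}{z-\zeta}\,d\zeta,\qquad
F_\alpha=\begin{cases}I/Q&\text{if }\Re z>\theta,\\ \widetilde\alpha+I/Q&\text{if }\Re z<\theta.\end{cases}
\]
We may move the contour by $\pm\tau$, so the residue theorem shows that $F_\alpha$ is holomorphic on $\tau/2<\Re z<1$. It also shows that $|F_\alpha|\le C\|\alpha\|(1+1/|Q|)$ there, and that $|F_\alpha|\le C\|\alpha\|/|Q|$ for $\Re z\ge1-\tau$.

On $0<\Re z\le\tau$, \eqref{eq:Q} gives $|I/Q|\le C\|\alpha\|\,|z+2|^{-\eta_0N}$. By Fourier inversion on vertical lines, $I/Q=\widetilde b$ on $\tau/4<\Re z<\tau$, where $b$ is a real function satisfying
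\[
|b(v)|\le C2^{-\eta_0N}\|\alpha\|\min\big(e^{-\tau v/4},e^{-\tau v}\big).
\]
In particular, $\|b\|\le C2^{-\eta_0N}\|\alpha\|$.

We now iterate to remove the part of $b$ on the negative axis. Start with $\alpha_0=\delta_0$, let $b_i$ be the function attached to $\alpha_i$, and let $\alpha_{i+1}=-b_i1_{v<0}$. Then
\[
\sum_i(\alpha_i+b_i)=\delta_0+\kappa,\qquad\text{where}\qquad\kappa=\sum_ib_i1_{v>0}\quad\text{and}\quad\|\kappa\|\le C2^{-\eta_0N}.
\]
The function $Z=1+\widetilde\kappa$ is holomorphic for $\Re z<\tau$, and $\sum_iF_{\alpha_i}$ continues it to $\Re z<1$. It has polynomial growth, and $|Z|\le C/|Q|$ for $\Re z\ge1-\tau$.

Let $\omega$ be the image of $(\delta_0+\kappa)/Z(0)$ under $v\mapsto re^{v/N}$, so that $W(s)=r^sZ(s/N)/Z(0)$. Since $N\beta(t/N)=n\beta(t/n)+O(\log(2+|t|/n))$, all three properties hold for small enough $\eta$.
\end{proof}

We fix $\eta$ and $\omega$ for the rest of the paper. Property (3) is designed to offset the factors
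\[
\gamma_{a,b}(s)=\pi^{s-n/2}\frac{\Gamma((n-a-s)/2)}{\Gamma((s-b)/2)}.
\]

\begin{lemma}\label{lemma:gamma}
Suppose $0\le a,b\le\sqrt n$, $\,n-\sqrt n\le\Re s\le n-a+1$, and $|n-a-s|\ge1$. Then
\[
|W(s)\gamma_{a,b}(s)|\le(2+|t|/n)^{-\eta n/2},\qquad t=\Im s.
\]
\end{lemma}

\begin{proof}
For $z=(n-a-s)/2$ we have $|\Gamma(z)|\le4|\Gamma(z+2)|$, and $1\le\Re(z+2)\le\sqrt n$. Integrating the estimate $\Re\psi(w)=\log|w|+O(1/|w|)$ along a horizontal segment yields
\[
\log\left|\frac{\Gamma((s-b)/2)}{\Gamma(z+2)}\right|=\int_0^{n/2}\log|x+it/2|\,dx+O\big(\sqrt n\log(n+|t|)\big).
\]
It follows that $\log|r^s\gamma_{a,b}(s)|\le n\beta(t/n)+O(\sqrt n\log(n+|t|))$. Now apply Proposition~\ref{prop:omega}(3).
\end{proof}

\subsection{Fourier transforms of determinant thresholds}

For $X=(x_1,\dots,x_j)$, let $q_i(X)$ be the distance from $x_i$ to the span of $x_1,\dots,x_{i-1}$. Let $q_i'(X)$ be its distance to the span of $x_{i+1},\dots,x_j$. We write $d(x_1,\dots,x_j)=q_1\cdots q_j$ for the volume spanned by these vectors. The next identity is classical (see \cite[Chapter~XVI]{FK}), and we include a proof to fix the normalization.

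\begin{lemma}\label{lemma:power}
If $\phi$ is a Schwartz function on $(\R^n)^j$ and $j-i<\Re\sigma_i<n-i+1$ for all $i$, then
\[
\int\phi\prod_iq_i^{-\sigma_i}=\prod_i\gamma_{i-1,j-i}(\sigma_i)\int\widehat\phi\,\prod_i(q_i')^{\sigma_i-n}.
\]
\end{lemma}

\begin{proof}
Both sides are $O(n)$-invariant tempered distributions. It suffices to compare them on the Gaussians $e^{-\pi|XT|^2}$, with $T$ upper triangular and $T_{ii}>0$. Indeed, differentiation with respect to $TT^{\mathsf T}$ then gives equality on all invariant polynomials times $e^{-\pi|X|^2}$, and these are dense among invariant Schwartz functions.

Each side equals $\prod_iT_{ii}^{\sigma_i-n}$ times its value at the identity matrix. Under the measure $e^{-\pi|X|^2}dX$, the $q_i$ are independent lengths of Gaussian vectors in dimensions $n-i+1$. The same is true of the $q_i'$, in dimensions $n-j+i$. In dimension $e$ such a length has moments $\E q^{-\sigma}=\pi^{\sigma/2}\Gamma((e-\sigma)/2)/\Gamma(e/2)$, and the identity follows.
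\end{proof}

Given $0=j_0<j_1<\dots<j_m=j\le\ell$, define a bounded function on $(\R^n)^j$ by
\begin{equation}\label{eq:K}
K(X)=\int\prod_{b=1}^m1\big[d(x_1,\dots,x_{j_b})<R_1\cdots R_{j_b}\big]\,d\omega(R_1)\cdots d\omega(R_j).
\end{equation}

\begin{proposition}\label{prop:K}
The Fourier transform of $K$ is a locally integrable function, and
\[
|\widehat K(\xi_1,\dots,\xi_j)|\le e^{-\eta n/4}\prod_{b=1}^md(\xi_{j_{b-1}+1},\dots,\xi_j)^{-A}.
\]
If $j=1$, then also $|\widehat K|\le1$.
\end{proposition}

\begin{proof}
For $s=(s_1,\dots,s_m)$, put $\sigma_i=\sum_{b:j_b\ge i}s_b$. Given a Schwartz function $\phi$, let
\[
M(s)=\int\phi\prod_bd(x_1,\dots,x_{j_b})^{-s_b}=\int\phi\prod_iq_i^{-\sigma_i}.
\]
This function is holomorphic where $\Re\sigma_i<n-i+1$ for all $i$. It decreases rapidly in the imaginary directions, because replacing $\phi$ with $x_i\cdot\nabla_{x_i}\phi$ multiplies it by $\sigma_i-n$. Mellin inversion gives
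\[
\int\phi K=\frac1{(2\pi i)^m}\int_{\Re s_b=A}M(s)\prod_{i=1}^jW(\sigma_i)\prod_{b=1}^m\frac{ds_b}{s_b}.
\]
Here we may integrate over the $R_i$ first, by Proposition~\ref{prop:omega}(1) and the inequality $\ell A\le\eta n$.

Move the contour for $s_m$ to $\Re s_m=n-mA$. Then $n-\sqrt n\le\Re\sigma_i\le n-A$ for every $i$, so Lemmas~\ref{lemma:gamma} and~\ref{lemma:power} apply. They yield the absolutely convergent formula
\begin{equation}\label{eq:Khat}
\widehat K=\frac1{(2\pi i)^m}\int\prod_{i=1}^jW(\sigma_i)\gamma_{i-1,j-i}(\sigma_i)(q_i')^{\sigma_i-n}\prod_{b=1}^m\frac{ds_b}{s_b}.
\end{equation}
For $j_{b-1}<i\le j_b$ we have $\Re\sigma_i=n-bA$. Hence $\prod_i|(q_i')^{\sigma_i-n}|$ is the product of determinants in the statement. To bound what remains, use $\Im\sigma_{j_1},\dots,\Im\sigma_{j_m}$ as variables of integration. By Lemma~\ref{lemma:gamma}, each contributes at most $\int(2+|t|/n)^{-\eta n/2}\,dt\le e^{-\eta n/4}$.

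When $j=1$, it remains to treat $0<|\xi|<1$. Move the contour in \eqref{eq:Khat} to $\Re s=n+1$, where the integral is at most $e^{-\eta n/4}|\xi|$. The only pole crossed is $s=n$. Its residue has absolute value $|W(n)|\vol(B^n_1)\le2^{-\eta n}$, because $\vol(B^n_r)\le(2\pi ec^2)^{n/2}=e^{n\beta(0)}$.
\end{proof}

\section{The $k$-point bound for sphere packing}\label{sec:kpoint}

\begin{proof}[Proof of Theorem~\ref{thm:kpoint}]
The upper bound comes from functions $f$ that vanish for $J\ne\emptyset$.

For the lower bound, let $h=-K$, with $K$ as in \eqref{eq:K} for $j=1$, and let $g=1+h$. Then $g(x)=0$ for $|x|<r$ and $|h(x)|\le e^{-\eta n}$ for $|x|\ge r$. Furthermore, $|\widehat h|\le1$ by Proposition~\ref{prop:K}. Let $T$ be a closed cube. Define a positive measure $\nu$ on subsets of $T$ of size at most $k$ by giving the sets $\{x_1,\dots,x_j\}$ the measure
\[
\frac{3^{-j}}{j!}\prod_{a<b}g(x_a-x_b)\,dx_1\cdots dx_j,
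\]
with $\nu(\{\emptyset\})=1$. This measure is supported on $I_k$.

Let $f$ satisfy the conditions for $\Delta_{k,\R^n}$. For $J\in I_{k-2}$, put
\[
w_J(x)=\tfrac131_T(x)\prod_{z\in J}g(x-z),\qquad\pi_J=\sum_{z\in J}\delta_z+w_J(x)\,dx.
\]
Since $k\le e^{\eta n}$, we have $0\le w_J\le e/3<1$. Sorting the terms of $B_kf$ according to whether $x$ and $y$ belong to $J$, and whether they coincide, gives
\[
\int_{S\ne\emptyset}B_kf(S)\,d\nu(S)=\int_{|J|\le k-2}\left(\iint f(x,y,J)\,d\pi_J(x)\,d\pi_J(y)+D_J\right)d\nu(J),
\]
where
\[
D_J=\int f(x,x,J)w_J(x)\,dx+\iint f(x,y,J)w_J(x)w_J(y)h(x-y)\,dx\,dy.
\]

We claim that $D_J\ge0$. By Mercer's theorem on $T$, it is enough to consider $f(x,y,J)=\phi(x)\phi(y)$. In that case, Plancherel's theorem and $|\widehat h|\le1$ show that the double integral is at least $-\int\phi^2w_J^2\ge-\int\phi^2w_J$, as claimed.

The integrals against $\pi_J\times\pi_J$ are nonnegative as well. We keep only the one with $J=\emptyset$, and use $B_kf(S)\le0$ for $|S|\ge2$, to obtain
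\[
\tfrac13\vol(T)B_kf(\{0\})\ge\tfrac19\iint_{T\times T}f(x,y,\emptyset)\,dx\,dy.
\]
As $T$ grows, the last integral is asymptotic to $\vol(T)$. Thus $B_kf(\{0\})\ge1/3$.
\end{proof}

\section{The higher-order bound for lattice packing}\label{sec:lattice}

The set $S_\ell\setminus\{0\}$ is closed. By \cite[Theorem~3.1 and Proposition~3.5]{CdLS}, the infimum defining $\Delta_{\lat,\ell}(n)$ is therefore unchanged if we allow only Schwartz functions, and we do so throughout this section.

\subsection{Comparison with the two-point bound}

The following extends \cite[Theorem~4.2]{CdLS}, which treats $\ell=2$.

\begin{lemma}\label{lemma:compare}
We have $\Delta_{\lat,\ell}(n)\le\Delta_2(n)$.
\end{lemma}

\begin{proof}
Let $f_1$ and $f_2$ be feasible at levels $1$ and $\ell-1$, and let $t>1$. Choose a Schwartz function $w\ge0$ on $(\R^n)^{\ell-1}$ with $0\le\widehat w\le\widehat w(0)=1$, such that $\widehat w$ is supported where $t\widehat f_2\ge1$. Choose a smooth function $\phi$ supported in $B^n_{r/2}$ with $\phi(0)=1$ and $\widehat\phi\ge0$. Then
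\[
f(x,X)=f_1(x)w(X)+f_1(0)\phi(x)\big(tf_2(X)-w(X)\big)
\]
is nonpositive on $S_\ell\setminus\{0\}$. It satisfies $\widehat f\ge0$, $\widehat f(0)\ge1$, and $f(0)=tf_1(0)f_2(0)$. Let $t\to1$ and induct on $\ell$.
\end{proof}

\subsection{Truncation along flags}

Let $M$ be a Euclidean lattice of rank at most $\ell$. For a sublattice $N$, let $d(N)$ be its covolume in its span, with $d(0)=1$. Call $N$ \emph{primitive} if $M/N$ is torsion-free. A \emph{flag} is a chain $0\subsetneq N_1\subsetneq\dots\subsetneq N_m\subseteq M$ of primitive sublattices, where $m=0$ is allowed.

\begin{lemma}\label{lemma:count}
If the nonzero vectors of $M$ have length at least $\lambda$, where $0<\lambda\le1$, then
\[
\sum_{\text{flags}}\ \prod_{b=1}^md(N_b)^{-A}\le(12\ell/\lambda)^B.
\]
\end{lemma}

\begin{proof}
There are at most $(3t/\lambda)^\ell$ vectors of length at most $t$ when $t\ge\lambda$. Hence $\sum_{v\ne0}|v|^{-A}\le A3^\ell\lambda^{-A}\le(6/\lambda)^A$. By Minkowski's second theorem, a primitive sublattice $N$ of rank $j$ contains independent vectors $v_1,\dots,v_j$ with $\prod|v_i|\le j^{j/2}d(N)$, and these vectors determine $N$. Thus $\sum_{\rk N=j}d(N)^{-A}\le(6\ell/\lambda)^{jA}$. The sum over flags is at most $\prod_{j=1}^\ell(1+(6\ell/\lambda)^{jA})$, which gives the result.
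\end{proof}

For $R=(R_1,\dots,R_\ell)\in[r,\infty)^\ell$, let $\mathcal P_R$ be the finite poset of nonzero primitive sublattices $N\subseteq M$ with $d(N)<R_1\cdots R_{\rk N}$. Let $\chi(\mathcal P_R)$ be the Euler characteristic of its complex of chains. We define
\[
G_R(M)=1-\chi(\mathcal P_R)=\sum_{\text{flags}}(-1)^m\prod_{b=1}^m1[N_b\in\mathcal P_R]
\]
and
\[
G(M)=\int G_R(M)\,d\omega(R_1)\cdots d\omega(R_\ell).
\]
The integral converges absolutely by Lemma~\ref{lemma:count} and Proposition~\ref{prop:omega}(1), since
\begin{equation}\label{eq:indicator}
1[N\in\mathcal P_R]\le\big(R_1\cdots R_{\rk N}/d(N)\big)^A.
\end{equation}
Call $M$ \emph{$r$-stable} if $d(N)\ge r^{\rk N}$ for every sublattice $N$. An $r$-stable lattice has no nonzero vector shorter than $r$.

\begin{proposition}\label{prop:G}
If $M$ is $r$-stable, then $G(M)\ge1/2$. Otherwise $G(M)=0$.
\end{proposition}

\begin{proof}
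Suppose $M$ is not $r$-stable. Choose a primitive sublattice $N_0$ minimizing $d(N_0)/r^{\rk N_0}$. The minimum is less than $1$, so $N_0\in\mathcal P_R$. Write $N\vee N_0$ for the smallest primitive sublattice containing $N$ and $N_0$. Submodularity of the determinant (see \cite{Grayson}) and the choice of $N_0$ give
\[
d(N\vee N_0)\le\frac{d(N)d(N_0)}{d(N\cap N_0)}\le d(N)\,r^{\rk(N\vee N_0)-\rk N}.
\]
Every $R_i$ is at least $r$, so $N\mapsto N\vee N_0$ is an order-preserving map from $\mathcal P_R$ to itself. Since $N\subseteq N\vee N_0\supseteq N_0$, the poset is contractible \cite[Section~1.5]{Quillen}. Thus $G_R(M)=0$ for every $R$, regardless of how the $R_i$ are ordered.

Suppose instead that $M$ is $r$-stable. For $R=(r,\dots,r)$ the poset is empty and $G_R(M)=1$. For general $R$, we apply \eqref{eq:indicator} and Lemma~\ref{lemma:count} to $r^{-1}M$ and find that $|G_R(M)|\le(12\ell)^B\prod_i(R_i/r)^{A\ell}$. By Proposition~\ref{prop:omega}(1),
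\[
|G(M)-1|\le(12\ell)^B\big((1+e^{-\eta n})^\ell-1\big).
\]
This tends to $0$, because $B\le2n^{3/5}$.
\end{proof}

\subsection{A summation formula}

For a primitive sublattice $U\subseteq\Z^\ell$, let $m_U$ be Lebesgue measure on
\[
\{X:XU=0\}=\Hom(\Z^\ell/U,\R^n),
\]
normalized by means of any basis of $\Z^\ell/U$. In particular, $m_{\Z^\ell}=\delta_0$. For $m_U$-almost every $X$, the group $X\Z^\ell$ is a lattice isomorphic to $\Z^\ell/U$, and we write $\lambda(X)$ for its minimal vector length when $X\ne0$. Set
\[
\cR=\sum_Um_U\qquad\text{and}\qquad d\mu(X)=G(X\Z^\ell)\,d\cR(X).
\]
The measure $\cR$ is the $\ell$-th moment of a random lattice, and $\mu$ is our imitation of a dense lattice packing. By Proposition~\ref{prop:G}, $\mu$ is a nonnegative measure supported on $S_\ell$, with $\mu(\{0\})=1$.

\begin{proposition}\label{prop:summation}
There is a function $E$ such that, for every Schwartz function $f$,
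\[
\int f\,d\mu=\widehat f(0)+\int_{\Xi\ne0}\widehat f(\Xi)\big(1+E(\Xi)\big)\,d\cR(\Xi),
\]
and
\[
|E(\Xi)|\le e^{-\eta n/4}\left(\frac{12\ell}{\min(1,\lambda(\Xi))}\right)^B.
\]
\end{proposition}

\begin{proof}
Expanding $G$ writes $\mu$ as a sum over all chains $U=N_0\subsetneq N_1\subsetneq\dots\subsetneq N_m$ of primitive sublattices of $\Z^\ell$. We first check convergence. For a Schwartz function $\phi$, passing to an orthonormal basis adapted to the chain shows that
\[
\int|\phi(X)|\prod_{b=1}^md(XN_b)^{-A}\,dm_U(X)\le C\,d(U)^{-(n-mA)}\prod_{b=1}^md(N_b)^{-A}.
\]
The covolumes on the right are taken in the standard lattice $\Z^\ell$, and $C$ does not depend on the chain. Since $n-mA\ge A$, the right side is summable by Lemma~\ref{lemma:count}. Together with \eqref{eq:indicator} and Proposition~\ref{prop:K}, this justifies all the rearrangements below, for both $f$ and $\widehat f$.

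Fix a chain with $m\ge1$, and choose a basis of $\Z^\ell$ adapted to it. In this basis, the corresponding term of $\mu$ is
\[
(-1)^m\,\delta_0\otimes K\otimes1.
\]
The three factors correspond to $U$, $N_m/U$, and $\Z^\ell/N_m$, and $K$ is the function \eqref{eq:K} with $j_b=\rk(N_b/U)$. Its Fourier transform, in the dual basis, is $(-1)^m\,1\otimes\widehat K\otimes\delta_0$. This is a multiple of $m_V$, where $V=N_m^\perp$. By Proposition~\ref{prop:K}, its density is at most
\[
e^{-\eta n/4}\prod_{b=0}^{m-1}d(\Xi N_b^\perp)^{-A}
\]
in absolute value. For fixed $V$, the chains $\Xi N_{m-1}^\perp\subsetneq\dots\subsetneq\Xi N_0^\perp$ run once through the nonempty flags of $\Xi\Z^\ell$. Lemma~\ref{lemma:count} therefore bounds the sum $E$ of these densities as claimed, and there are no such terms when $V=\Z^\ell$.

Finally, the chains with $m=0$ contribute $\cR$. This measure is its own Fourier transform, because $\widehat{m_U}=m_{U^\perp}$.
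\end{proof}

\subsection{Nearly degenerate frequencies}

The density $1+E$ may be negative where $\lambda(\Xi)$ is extremely small. To control that region, we test $f$ against actual lattices of very low density. We use the mean value theorem of Siegel and Rogers \cite{Rogers}. It says that if $\mathcal L$ is a Haar-random lattice in $\R^n$ of covolume $1/D$, if $j<n$, and if $F\ge0$ is a Borel function, then
\begin{equation}\label{eq:rogers}
\E\sum_{\substack{\xi_1,\dots,\xi_j\in\mathcal L\\\text{linearly independent}}}F(\xi_1,\dots,\xi_j)=D^j\int F.
\end{equation}

\begin{proposition}\label{prop:degenerate}
Let $f$ be a feasible Schwartz function, let $0<p\le n^{-2\ell}$, and let $\Omega_p=\{\Xi\ne0:p/2\le\lambda(\Xi)<p\}$. Then
\[
\int_{\Omega_p}\widehat f\,d\cR\le p^{n/3}f(0).
\]
\end{proposition}

\begin{proof}
Take $D=r^np^{-2\ell}$, so that the dual lattice $\mathcal L^*$ has covolume $D$. Consider the random variables
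\[
\Sigma=\sum_{\Xi\in\mathcal L^\ell\cap\Omega_p}\widehat f(\Xi)\qquad\text{and}\qquad Y=e^\pi\sum_{x\in\mathcal L^*\setminus\{0\}}e^{-\pi|x|^2/r^2}.
\]
If $Y<1$, then $\mathcal L^*$ has no nonzero vector shorter than $r$. In that case Poisson summation over $(\mathcal L^*)^\ell$ gives $\Sigma\le D^\ell f(0)$. Moreover, $\Sigma=0$ unless $\mathcal L$ has a nonzero vector shorter than $p$, and by \eqref{eq:rogers} this has probability at most $D\vol(B^n_p)\le Dp^n$. Hence
\begin{equation}\label{eq:upperSigma}
\E\big[(1-Y)\Sigma\big]\le D^{\ell+1}p^nf(0).
\end{equation}

On the other hand, sorting the matrices $\Xi$ by their kernels $U$ in $\Z^\ell$ gives
\[
\E\Sigma=\sum_UD^{\ell-\rk U}\int_{\Omega_p}\widehat f\,dm_U\ge\int_{\Omega_p}\widehat f\,d\cR,
\]
and $\E\Sigma$ is finite. We claim that $\E[Y\Sigma]\le\frac12\E\Sigma$. By Poisson summation,
\[
e^{-\pi}Y=-1+\sum_{\xi\in\mathcal L}\phi(\xi),\qquad\text{where }\phi(\xi)=p^{2\ell}e^{-\pi r^2|\xi|^2}\text{ and }D\!\int\phi=1.
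\]
We apply \eqref{eq:rogers} to the pairs $(\Xi,\xi)$. Those in which $\xi$ lies outside the span of $\Xi$ contribute exactly $\E\Sigma$, which cancels the contribution of the $-1$.

In the remaining pairs, $\xi=\Xi a$ for some $a\in(\Z^\ell/U)\otimes\Q$. Let $q$ be the order of $a$ modulo $\Z^\ell/U$. The condition $\Xi a\in\mathcal L$ says that $\Xi$ extends to a map into $\mathcal L$ from a superlattice of index $q$, and changing to a basis of that superlattice multiplies the integral in \eqref{eq:rogers} by $q^{-n}$. It follows that
\[
\E[Y\Sigma]\le e^\pi\,\E\Sigma\cdot\sup_{\Xi\in\Omega_p}\sum_{q\ge1}q^{-n}\sum_{\xi\in q^{-1}\Xi\Z^\ell}\phi(\xi).
\]
The lattice $q^{-1}\Xi\Z^\ell$ has at most $(1+4qt/p)^\ell$ vectors of length at most $t$. The inner sum is therefore at most $p^{2\ell}(C\ell q/p)^\ell$, and the supremum is at most $2(C\ell p)^\ell=o(1)$. This proves the claim.

Combining the claim with \eqref{eq:upperSigma} and the inequality $r^{\ell+1}\le n^\ell\le p^{-1/2}$, we conclude that
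\[
\int_{\Omega_p}\widehat f\,d\cR\le2D^{\ell+1}p^nf(0)\le2p^{n/2-2\ell(\ell+1)}f(0)\le p^{n/3}f(0).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
The upper bound is Lemma~\ref{lemma:compare}. For the lower bound, let $f$ be a feasible Schwartz function, and set $p_0=n^{-2\ell}$. Since $\ell\le n^{1/5}$,
\[
(12\ell/p_0)^B=\exp\big(O(\ell^4\log n)\big)=e^{o(n)}.
\]
Proposition~\ref{prop:summation} therefore gives $|E(\Xi)|\le1$ whenever $\lambda(\Xi)\ge p_0$. Up to a null set, the remaining nonzero $\Xi$ lie in the sets $\Omega_p$ with $p=2^{-i}p_0$ and $i\ge0$. By Proposition~\ref{prop:degenerate},
\[
\int_{\lambda(\Xi)<p_0}\widehat f\,|E|\,d\cR\le f(0)\sum_p(24\ell/p)^Bp^{n/3}\le f(0).
\]
Now $\mu$ is nonnegative and supported on $S_\ell$, with $\mu(\{0\})=1$, while $\widehat f\ge0$. Thus
\[
f(0)\ge\int f\,d\mu\ge\widehat f(0)-f(0).
\]
It follows that $f(0)\ge1/2$, and hence $\Delta_{\lat,\ell}(n)\ge2^{-1/\ell}\vol(B^n_{r/2})$.
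\end{proof}

\end{document}
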